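# Memory-Hard Functions in the Quantum Random Oracle Model

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove a pebbling reduction in the quantum random oracle model. If a quantum algorithm evaluates a hash-labeled graph with $w$-bit labels while holding $s_t$ qubits in round $t$, then the graph can be pebbled with at most $4s_t/w$ pebbles at each step $t$. If the algorithm is unitary, the pebbling can be made reversible at the cost of another factor of two. This gives the first functions proved memory-hard against quantum algorithms, and an exponential time–space separation for a problem with short output.

We also show that scrypt, which is maximally memory-hard classically, is not maximally memory-hard quantumly. For polylogarithmic label length, its quantum cumulative memory lies between $n^{3/2}$ and $n^{9/5+o(1)}$, whereas its classical cost is quadratic.

## 1. Introduction

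### 1.1 The problem and previous results

A memory-hard function [Per09] can be evaluated with $n$ hash calls, but every efficient evaluation must hold much memory for a long time. Such functions are the standard tool for password hashing. Their classical theory rests on two theorems.

* Alwen and Serbinenko [AS15], building on Dwork, Naor and Wee [DNW05], showed that any classical evaluation of a hash-labeled graph yields a pebbling of comparable cost.
* Alwen, Chen, Pietrzak, Reyzin and Tessaro [ACPRT17] showed that scrypt needs cumulative memory $\Omega(n^2w)$, the largest possible order.

Whether these theorems survive quantum queries has been open. Blocki, Holman and Lee [BHL22] introduced parallel reversible pebbling to design quantum attacks. They pointed out that no reduction justifies its use for lower bounds, and that there are technical barriers to extending [AS15] to quantum queries.

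To my knowledge, the best previous quantum lower bounds are these.

* Hash chains need $\Omega(n)$ rounds [CFHL21, BLZ21]. This gives cumulative memory only $\Omega(nw)$.
* Beame and Kornerup [BK23] prove cumulative memory bounds for problems with long outputs, such as sorting.
* Hao, Huang and Liu [HHL26] and Gao, Ji and Xie [GJX26] prove tradeoffs for specially designed problems with short outputs. There, limiting memory raises the query complexity polynomially, and [HHL26] raises the question of an exponential separation. Ding and Zhandry [DZ26] list these two as the only known unrestricted quantum time–space tradeoffs with short output.

We show that the first classical theorem extends to quantum algorithms and the second does not.

### 1.2 Definitions

Logarithms are binary. The oracle $H:\mathcal D\to\{0,1\}^w$ is uniformly random, with $\mathcal D$ finite.

**Algorithms.** The memory is a Hilbert space spanned by bit strings of bounded length. A fixed convention parses each string as a list of at most $q$ pairs $(a,y)\in\mathcal D\times\{0,1\}^w$, followed by work bits. The memory starts as the empty string. Each round $t=1,\dots,T$ has three steps:

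1. The algorithm applies an arbitrary channel independent of $H$.
2. The length $s_t$ of the string is measured.
3. The query $O_H$ replaces each listed $y$ by $y\oplus H(a)$.

A final channel and measurement produce the output. Thus $s_t$ counts both qubits and classical bits, and may depend on measurement outcomes. We call $(s_1,\dots,s_T)$ the *profile* and $\sum_t s_t$ the *cumulative memory*. Put $s_0=0$.

An algorithm is *unitary* if its profile is fixed and, before the final step, it only makes queries, applies unitaries, allocates qubits in state $|0\rangle$, and releases qubits that are in state $|0\rangle$.

**Pebbling.** Let $G$ be a directed acyclic graph on $[n]$, numbered topologically, with set of sinks $Z$. Write $\mathrm{par}$ for the set of parents. A *walk* is a sequence $P_0,\dots,P_T\subseteq[n]$ with
$$Z\subseteq P_T,\qquad \mathrm{par}(P_t\setminus P_{t-1})\subseteq P_{t-1}.$$
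It is *reversible* if $\mathrm{par}(P_t\triangle P_{t-1})\subseteq P_{t-1}\cap P_t$ for all $t$. A *pebbling* is a walk with $P_0=\emptyset$. Let $\mathrm{cc}(G)$ be the minimum of $\sum_t|P_t|$ over pebblings of any length.

**The functions.** Fix an input $x\in\{0,1\}^w$. The *labeling function* of $G$ is
$$f_G^H(x)=(X_u)_{u\in Z},\qquad X_v=H\big(x,v,(X_u)_{u\in\mathrm{par}(v)}\big).$$

As in [ACPRT17], *scrypt* means its core ROMix. Here $n$ is a power of two, $X_0=x$, and
$$X_i=H(X_{i-1})\quad(1\le i\le n),$$
$$X_i=H(X_{i-1}\oplus X_{c_i}),\quad c_i=X_{i-1}\bmod n\quad(n<i\le 2n).$$
The output is $X_{2n}$.

### 1.3 Results

**Theorem 1 (quantum pebbling reduction).** Let $N=n(T+1)$ and suppose
$$w\ge128\log^2(2N)+8\log(2q).\tag{1}$$
Consider any quantum algorithm with $T\ge1$ rounds of at most $q$ queries.

(a) With probability at least $1-4\cdot2^{-w/8}$, either its output differs from $f_G^H(x)$, or $G$ has a pebbling with $|P_t|\le4s_t/w$ for all $t$.

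(b) If the algorithm is unitary, the same holds with a reversible pebbling satisfying $|P_t|\le8s_t/w$.

The bound holds round by round, so pebbling lower bounds transfer directly.

**Corollary 2.** There is an absolute $\varepsilon>0$ such that, for large $w$ and $n,T,q\le2^{\varepsilon\sqrt w}$, the following hold for successful runs, outside an event of probability $2^{-\Omega(w)}$.

1. Evaluating $f_G^H$ takes cumulative memory at least $w\cdot\mathrm{cc}(G)/4$. For bounded indegree, a classical algorithm that follows an optimal pebbling matches this up to a constant factor.
2. This bound is $\Omega(n^2w/\log n)$ for the graphs of [ABP17] and for DRSample [ABH17]. It is $\tilde\Omega(n^{7/4}w)$ for the Argon2i graph [BZ17].
3. For some graphs of indegree two with one sink, evaluation requires $\Omega(nw/\log n)$ qubits in each of $\Omega(n)$ rounds.

Item 2 uses the cited bounds $\mathrm{cc}(G)=\Omega(n^2/\log n)$ and $\tilde\Omega(n^{7/4})$, which hold with high probability over the sampled graphs. Item 3 uses the indegree-two graphs of [ABP18], all of whose pebblings hold $\Omega(n/\log n)$ pebbles for $\Omega(n)$ steps. Multiple sinks can be merged by a binary tree.

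Taking $w=n^2$ in item 3 gives an exponential separation. The output is a single oracle value and $n$ classical queries suffice. With $o(nw/\log n)$ qubits, $2^{\Omega(n)}$ quantum queries are necessary.

**Theorem 3 (scrypt).**

(a) Suppose $w\ge K_0(\log^2(nT)+\log q)$ for a large absolute constant $K_0$. Except with probability $2^{-\Omega(w)}+2^{-\Omega(\sqrt n)}$, a quantum algorithm either fails to compute scrypt or uses cumulative memory $\Omega(n^{3/2}w)$.

(b) For $\log n\le w\le n$, a quantum algorithm computes scrypt in $O(n)$ rounds with $n^{4/5+o(1)}w^2$ qubits. For every $H$, its error probability is $2^{-\Omega(n^{1/5})}$.

For $w=\lceil\log^3n\rceil$, part (b) gives cumulative memory $n^{9/5+o(1)}$, polynomially below the classical lower bound.

### 1.4 Ideas and credit

Our starting point is the query-with-sketch method of Garg, He, Li, Papakonstantinou and Yang [GHLPY26]. They treat the current memory as an arbitrary sketch and take a union bound over its values. It then suffices that a block of answers has conditional min-entropy well above the sketch length. Related arguments go back to Borodin and Cook [BC82] and, for quantum algorithms, to [KŠW07].

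We apply this idea to amplitudes. The computation is expanded as a sum over histories, and each history determines a walk in the manner of [DNW05, AS15]. The sketch is the memory at time $t$. The block of answers is the set of labels that are later used before being recomputed.

This shows that histories with too many pebbles at one fixed time have tiny total amplitude. A union bound over times is invalid, because the smallness depends on cancellation. Instead we locate an overloaded time by a binary search in the style of Savitch [Sav70]. The search inspects only $O(\log N)$ configurations, and the min-entropy gain pays for all of them.

The scrypt algorithm combines Bennett's reversible simulation [Ben89], Feynman's clock states [Fey86], and Nisan–Wigderson designs [NW94].

## 2. The reduction

### 2.1 Planting the labels

We prove a more general statement, which also covers scrypt. A *$\kappa$-scheme* on $G$ consists of a fixed function $H_0:\mathcal D\to\{0,1\}^w$, independent random labels $X_v\in\{0,1\}^w$, and addresses $a_v\in\mathcal D$. Each $a_v$ is a function of the labels of the parents of $v$. We require two min-entropy conditions.

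* **(U1)** $\Pr[X_v=y]\le2^{-\kappa}$ for all $v,y$.
* **(U2)** For every $U\subseteq\mathrm{par}(v)$ and every fixing of the labels outside $U$, we have $\Pr[a_v=a]\le2^{-\kappa|U|}$ for all $a$.

The algorithm must output $(X_u)_{u\in Z}$, given the oracle
$$H_X(a)=H_0(a)\oplus\bigoplus_{v:\,a_v=a}\big(X_v\oplus H_0(a)\big).$$
When the addresses are distinct, $H_X$ is $H_0$ reprogrammed to send each $a_v$ to $X_v$.

**Theorem 4.** Theorem 1 holds for every $\kappa$-scheme, with $\kappa$ in place of $w$ in (1) and in the conclusions.

To deduce Theorem 1, take uniform labels and the distinct addresses $a_v=(x,v,(X_u)_{u\in\mathrm{par}(v)})$. For each $H_0$ this is a $w$-scheme. Now choose $H_0$ uniformly. We have $H_X=h$ exactly when $X$ is the labeling defined by $h$ and $H_0$ agrees with $h$ off the $n$ addresses. This has probability
$$2^{-wn}\,2^{-w(|\mathcal D|-n)}=2^{-w|\mathcal D|}.\tag{2}$$
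So $H_X$ is uniform and $X$ is its labeling, as required.

### 2.2 Histories

Purify the algorithm. Its step before query $t$ becomes an isometry $V_t$ from the memory to the memory and a fresh environment register. That register records $s_t$ and is never touched again. Let $V_{T+1}$ produce the output. Below we use only that each $V_t$ is a contraction independent of $X$.

Let $E_v$ be the unitary that XORs $X_v\oplus H_0(a_v)$ into the answer of every listed pair with address $a_v$. Then
$$O_{H_X}=E_1\cdots E_n\,O_{H_0}.$$
These factors commute, are Hermitian, and preserve string length. Put $D_v=E_v-I$. Let $\Pi_a$ project onto the strings that list address $a$. Then
$$\|D_v\phi\|\le2\|\Pi_{a_v}\phi\|,\qquad\sum_a\Pi_a\preceq qI.\tag{3}$$
For $u\in Z$, let $F_u$ project onto outputs whose $u$-component is $X_u$. Let $\psi$ be the final vector after all the $F_u$ are applied. The success probability is $\mathbb E_X\|\psi\|^2$.

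The positions of the operators $E_v$ and $F_u$ in this circuit are called *slots*.

* Slot $(t,v)$ holds the copy of $E_v$ in round $t$. It *writes* $v$ and *reads* the parents of $v$.
* The *check slot* of $u\in Z$ holds $F_u$ and reads $u$.

A slot *touches* the nodes it reads or writes. Its operator depends only on the labels of those nodes. Slots are ordered by increasing round, and by decreasing $v$ within a round. Check slots come last. There are at most $N$ slots.

A *history* $\pi$ is a set of *marked* slots that contains all check slots. Define $\psi_\pi$ by replacing $E_v$ with $D_v$ at marked slots and with $I$ at unmarked slots. Expanding $E_v=I+D_v$ gives
$$\psi=\sum_\pi\psi_\pi.$$
For a set $C$ of histories, write $\psi_C=\sum_{\pi\in C}\psi_\pi$.

For $0\le t\le T$, let $P_t(\pi)$ be the set of nodes $u$ such that the first marked slot after round $t$ touching $u$ exists and reads $u$.

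**Lemma 5.** For every history, $P_0,\dots,P_T$ is a walk.

*Proof.* The check slots give $P_T=Z$. If $v\in P_t\setminus P_{t-1}$, then round $t$ has a marked slot that writes $v$, namely $(t,v)$. This slot reads each parent $u$ of $v$. It precedes $(t,u)$, the only slot of that round that writes $u$. Hence $u\in P_{t-1}$. ∎

Let $\sigma$ be a slot after round $t$ that reads $u$. The *pattern* $C(t,u,\sigma)$ is the set of histories in which $\sigma$ is marked and all slots touching $u$ after round $t$ and before $\sigma$ are unmarked. Then
$$\mathbf 1[u\in P_t(\pi)]=\sum_\sigma\mathbf 1[\pi\in C(t,u,\sigma)].\tag{4}$$

### 2.3 A min-entropy lemma for amplitudes

**Lemma 6.** Let $C$ be an intersection of at most $m$ patterns. Suppose that, for one time $t$, these include $C(t,u,\sigma_u)$ for $r$ distinct nodes $u$. Let $\Sigma$ project the environment onto a set of profiles that all have $s_t\le s$. Then
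$$\mathbb E_X\|\Sigma\psi_C\|^2\le2^{s+1}\,4^m\,(q2^{-\kappa})^r.$$

*Proof.* Assume $C$ is nonempty. It forces at most $m$ slots to be marked, forces some others to be unmarked, and imposes nothing else. So $\psi_C$ is produced by a single circuit. Among the query slots, those forced marked hold $D_v$, those forced unmarked hold $I$, and the rest hold $E_v$. Every factor is a contraction except the $D_v$, which have norm at most 2.

Suppose $m_1$ of the slots forced marked lie in rounds up to $t$. Cut the circuit after round $t$ and project the memory onto lengths at most $s$. This leaves $\Sigma\psi_C$ unchanged. The vector at the cut has norm at most $2^{m_1}$ for every $X$.

Let $B$ be the remainder of the circuit, restricted to memories of length at most $s$. It does not act on the earlier environment. Bounding its operator norm by its Hilbert–Schmidt norm gives
$$\|\Sigma\psi_C\|^2\le4^{m_1}\sum_{y:\,|y|\le s}\|B|y\rangle\|^2.\tag{5}$$
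This is the union bound over sketches. The sum has fewer than $2^{s+1}$ terms.

Fix $y$ and follow $|y\rangle$ through $B$. Consider a slot that equals $\sigma_u$ for at least one of the $r$ nodes, and let $U$ be the set of those nodes. Every earlier slot of $B$ that touches $U$ holds the identity. So the incoming vector $\phi$ does not depend on the labels $X_U$.

Fix all other labels. If the slot holds $D_v$, then (3) and (U2) give
$$\mathbb E_{X_U}\|D_v\phi\|^2\le4\sum_a\Pr[a_v=a]\,\|\Pi_a\phi\|^2\le4\,(q2^{-\kappa})^{|U|}\|\phi\|^2.$$
If it is a check slot, then $U=\{u\}$, and (U1) gives $\mathbb E_{X_u}\|F_u\phi\|^2\le2^{-\kappa}\|\phi\|^2$.

Average over the other labels and apply these inequalities in circuit order, using the norm bounds at all other positions. This gives
$$\mathbb E_X\|B|y\rangle\|^2\le4^{m-m_1}(q2^{-\kappa})^r.$$
Substitute into (5). ∎

### 2.4 Finding an overloaded time

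Put $\ell=\lfloor2\log(2N)\rfloor$.

**Lemma 7.** Let $k_0,\dots,k_T\in\{1,2,4,\dots\}$. Suppose no walk has $|P_t|<k_t$ for all $t$. Then there is a deterministic procedure that, given any walk, adaptively inspects at most $\ell$ of its sets $P_{t_1},\dots,P_{t_j}$ and stops with
$$|P_{t_j}|\ge\max_{i\le j}k_{t_i}.$$
The same holds with "reversible walk" throughout.

*Proof.* Call an interval $I\subseteq\{0,\dots,T\}$ *stuck* if no walk agrees with the given one outside $I$ and has $|P_t|<k_t$ throughout $I$. Walks are defined by conditions on consecutive sets and on the last set. So whether $I$ is stuck depends only on the sets immediately before and after $I$, where these exist. A stuck interval contains a time with $|P_t|\ge k_t$. In particular, it is nonempty and $\min_Ik_t\le n$.

The procedure maintains a stuck interval whose neighboring sets have been inspected. It starts with $\{0,\dots,T\}$.

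In one stage, let $k=\min_Ik_t$ and let $\mu$ be a median of $I$. Among the times in $I$ with $k_t=k$, inspect the last one at or before $\mu$ and the first one at or after $\mu$. At least one of these exists. Stop as soon as an inspected set has size at least $k$.

Otherwise, deleting the inspected times splits $I$ into at most three nonadjacent intervals. One of them is stuck, since replacements for all of them would combine into a replacement for $I$. The procedure can tell which ones are stuck from the inspected sets. It continues with the first.

Each piece either has size at most $|I|/2$ or contains no time with $k_t=k$. So each stage except the last halves $|I|$ or at least doubles $\min_Ik_t$. There are therefore at most $\log(T+1)+\log n+1=\log(2N)$ stages, with at most two inspections each. The inspected values $k_t$ never decrease, which gives the final inequality. ∎

### 2.5 Proof of Theorem 4(a)

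Call a profile *bad* if no pebbling has $|P_t|\le4s_t/\kappa$ for all $t$. Let $\Sigma_{\rm bad}$ project onto the bad profiles. We must bound $\mathbb E_X\|\Sigma_{\rm bad}\psi\|^2$.

**Expansion.** For a bad profile, let $k_t$ be the least power of two that is at least $\max(1,2s_t/\kappa)$. Then $k_0=1$, and $|P_t|<k_t$ implies $|P_t|\le4s_t/\kappa$. So Lemma 7 applies.

A *transcript* for this profile is a list $(t_i,Q_i)_{i\le j}$ of the times and sets that the procedure sees on some walk. Since the procedure is deterministic, every walk agrees with exactly one transcript. By Lemma 5, every history therefore satisfies
$$1=\sum_{\text{transcripts}}\ \prod_{i\le j}\mathbf 1[P_{t_i}=Q_i].\tag{6}$$
Expand each factor by inclusion–exclusion,
$$\mathbf 1[P_t=Q]=\sum_{R\supseteq Q}(-1)^{|R|-|Q|}\prod_{u\in R}\mathbf 1[u\in P_t],$$
and then apply (4). A resulting *term* is a list
$$\xi=\big(t_i,\,Q_i,\,R_i,\,(\sigma_{i,u})_{u\in R_i}\big)_{i\le j}.$$
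It determines a sign $\epsilon_\xi$ and the set $C_\xi=\bigcap_{i,u}C(t_i,u,\sigma_{i,u})$. Its *rank* is $r=\max_i|R_i|$.

Let $\Sigma_\xi$ project onto the bad profiles for which $(t_i,Q_i)_{i\le j}$ is a transcript. Multiply (6) by the component of $\psi_\pi$ with the given profile, and sum over histories and bad profiles. This gives the exact identity
$$\Sigma_{\rm bad}\psi=\sum_\xi\epsilon_\xi\,\Sigma_\xi\psi_{C_\xi}.\tag{7}$$

**Size of one term.** Take a term of rank $r$, and choose $i$ with $|R_i|=r$. By Lemma 7, every profile counted by $\Sigma_\xi$ satisfies
$$r\ge|Q_j|\ge k_{t_i}\ge\max(1,2s_{t_i}/\kappa).$$
Apply Lemma 6 at time $t_i$, with $s=r\kappa/2$ and $m=r\ell$:
$$\big(\mathbb E_X\|\Sigma_\xi\psi_{C_\xi}\|^2\big)^{1/2}\le\big(2^\ell\sqrt{2q}\;2^{-\kappa/4}\big)^r.$$

**Number of terms.** A term of rank $r$ has at most $\ell$ entries. An entry is specified by a time and a set of at most $r$ triples $(u,\sigma_{i,u},\mathbf 1[u\in Q_i])$. There are at most $2nN\le N^2$ possible triples. Allowing an entry to be absent, each has at most $(T+2)(N^2+1)^r\le(2N^3)^r$ possibilities. So there are at most $(2N^3)^{r\ell}$ terms of rank $r$.

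**Summation.** Hypothesis (1), with $\kappa$ in place of $w$, implies
$$(2N)^{4\ell}\sqrt{2q}\le2^{\kappa/16}.\tag{8}$$
The triangle inequality in $L^2$, applied to (7), now gives
$$\big(\mathbb E_X\|\Sigma_{\rm bad}\psi\|^2\big)^{1/2}\le\sum_{r\ge1}\big((4N^3)^\ell\sqrt{2q}\;2^{-\kappa/4}\big)^r\le\sum_{r\ge1}2^{-r\kappa/16}\le2\cdot2^{-\kappa/16}.$$
Squaring proves the claim. ∎

## 3. Unitary algorithms: proof of Theorem 4(b)

Now $V_1,\dots,V_T$ are contractions between memory spaces, with no environment. We can therefore also read the circuit backwards.

Scan rounds $t,t-1,\dots,1$, each in order of decreasing $v$. Let $P'_t(\pi)$ contain $u$ if the first marked slot in this scan that touches $u$ exists and reads $u$. Define *backward patterns* from this scan, so that the analogue of (4) holds. Put $\hat P_t=P_t\cup P'_t$.

**The sequence $\hat P$ is a reversible walk.** Clearly $Z\subseteq\hat P_T$. If a marked slot of round $t$ reads $u$, then $u\in P_{t-1}$ and $u\in P'_t$, so $u\in\hat P_{t-1}\cap\hat P_t$. If no marked slot of round $t$ touches $u$, its membership does not change at step $t$. Hence $v\in\hat P_t\triangle\hat P_{t-1}$ forces $(t,v)$ to be marked. That slot reads all parents of $v$, so they lie in $\hat P_{t-1}\cap\hat P_t$.

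**Lemma 6 extends.** The patterns other than the $r$ distinguished ones may be of either kind, since we used only that they force slots. Suppose the distinguished patterns are all backward. Let $A$ be the circuit for $\psi_C$ through round $t$. Then
$$\|A|\mathrm{start}\rangle\|^2\le\sum_{|y|=s_t}\|A^\dagger|y\rangle\|^2.$$
The query factors within a round commute and are Hermitian. So $A^\dagger$ can be written with its slots in the order of the backward scan, and the argument for $B$ applies to $A^\dagger$. The part after round $t$ is bounded by its norm. This gives the same inequality.

**Summation.** Repeat Section 2.5 for $\hat P$ and reversible walks. Let $k_t$ be the least power of two that is at least $\max(1,4s_t/\kappa)$. Before expanding into patterns, substitute
$$\mathbf 1[u\in\hat P_t]=\mathbf 1[u\in P_t]+\mathbf 1[u\in P'_t]-\mathbf 1[u\in P_t]\,\mathbf 1[u\in P'_t].$$
Each $u\in R_i$ now carries a forward slot, a backward slot, or both. There are at most $2n(N^2+2N)\le2N^3$ possible triples, and hence at most $(4N^4)^{r\ell}$ terms of rank $r$.

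In a set $R_i$ of size $r$, at least $r/2$ nodes have patterns in the same direction. Lemma 6, with $s=r\kappa/4$ and $m=2r\ell$, bounds the term in $L^2$ by $(4^\ell\sqrt{2q}\,2^{-\kappa/8})^r$. By (8), the total is again at most $\sum_{r\ge1}2^{-r\kappa/16}\le2\cdot2^{-\kappa/16}$. ∎

## 4. The lower bound for scrypt: proof of Theorem 3(a)

**Planting.** Sample $X_1,\dots,X_{2n}$ and $H_0$ uniformly and independently. Let $a_i$ be the argument of $H$ in the definition of $X_i$.

Condition on the labels before $X_{i-1}$ and on the low $\log n$ bits of $X_{i-1}$. The earlier addresses are then fixed, and $a_i$ is uniform over $2^w/n$ values. So the addresses are distinct except with probability $2n^32^{-w}$. On that event, calculation (2) applies. Hence $(H_X,X)$ is within statistical distance $2n^32^{-w}$ of a uniform oracle with its true labels.

Now condition on $H_0$ and on the low $\log n$ bits of every label. This fixes a graph $G_c$ on $[2n]$: a path, together with an edge $c_i\to i$ for each $i>n$ with $c_i\ne0$. The labels remain independent, each with min-entropy $w-\log n$. Each address is, up to a constant, the XOR of at most two distinct labels. So this is a $\kappa$-scheme with $\kappa=(w-\log n)/2$.

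By Theorem 4, it remains to prove that $\mathrm{cc}(G_c)=\Omega(n^{3/2})$ with probability $1-2^{-\Omega(\sqrt n)}$. The argument is in the style of the dispersed-graph bound of [ABP17].

**The pebbling bound.** Let $m=2^{\lfloor(\log n)/2\rfloor}$. Split $\{0,\dots,n-1\}$ into $n/m\ge m$ *cells* of $m$ consecutive indices. Split $\{n+1,\dots,2n\}$ into *groups* of $m$ consecutive nodes. A group is *good* if its indices $c_i$ hit the upper halves of at least $m/4$ cells.

The $c_i$ are independent and uniform. Until $m/4$ upper halves are hit, each $c_i$ hits a new one with probability at least $3/8$. By Hoeffding's inequality, all groups are good except with probability $ne^{-m/32}$. Assume they are.

Fix a pebbling, and let $t_v$ be the first time $v$ is pebbled. These times increase strictly with $v$. For two consecutive groups $v+1,\dots,v+2m$, we claim
$$\sum_{t_v\le t<t_{v+2m}}|P_t|\ge m^2/16.$$
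This is clear if $|P_t|\ge m/8$ throughout $[t_v,t_{v+m})$. Otherwise pick a time $t$ in that range with $|P_t|<m/8$. At least $m/8$ of the cells whose upper halves are hit by the second group have no pebble at time $t$.

In each such cell, the node that is hit must be pebbled during $(t,t_{v+2m})$. So must every earlier node of the cell. That is at least $m/2$ nodes per cell, which proves the claim.

Summing over $n/(2m)$ disjoint pairs of groups gives $\mathrm{cc}(G_c)\ge nm/32$. ∎

## 5. The quantum algorithm for scrypt: proof of Theorem 3(b)

We build a reusable quantum state of $n^{4/5+o(1)}w^2$ qubits from which any of $X_0,\dots,X_{n-1}$ can be read in two rounds.

Let $n$ be large, let $L=\lceil n^{1/5}\rceil$, and let $p$ be a prime in $[n^{2/5},2n^{2/5}]$. Store the checkpoints $X_0,X_L,X_{2L},\dots$ classically, in $O(n^{4/5}w)$ bits. We use a separate *table* for each of the $w$ bit positions. Fix one position, and let $Y_j$ be that bit of $X_j$, for $0\le j<n$.

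### 5.1 One periodic process per label

We recall Bennett's construction. For $a\le b^h$, the map $|x,y\rangle\mapsto|x,y\oplus H^a(x)\rangle$ takes at most $2^ha$ queries and $hb$ clean auxiliary registers. To see this, split the chain into at most $b$ pieces of length at most $b^{h-1}$, compute their endpoints recursively, and uncompute all but the last.

Take $h=\lceil\sqrt{\log L}\rceil$ and $b=2^h$. Put $\Lambda=2^{h+1}L=n^{1/5+o(1)}$, so that $2\le\Lambda<p$.

Process $j$ computes $X_j$ from the preceding checkpoint, applies the phase $(-1)^{Y_j}$, and uncomputes. Write it as unitaries $U_{j,0},\dots,U_{j,\Lambda-1}$ on a workspace of $wn^{o(1)}$ qubits, each using at most one query. Their product sends $|0\rangle$ to $(-1)^{Y_j}|0\rangle$.

Set $U_{j,\tau}=I$ for $\Lambda\le\tau<p$, and extend with period $p$. Define
$$|\phi_j(\tau)\rangle=U_{j,\tau-1}\cdots U_{j,0}|0\rangle.$$
Then
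$$|\phi_j(\tau+p)\rangle=(-1)^{Y_j}|\phi_j(\tau)\rangle.\tag{9}$$
In particular, $\phi_j$ is well defined on $\mathbb Z_{2p}$.

### 5.2 Correlated clocks

Assign to the indices $j$ distinct polynomials of degree at most two over $\mathbb F_p$. Take them from $\lceil n/p\rceil\le p^2$ *classes*, where a class consists of polynomials that differ by a constant. Let $\Gamma_j\subseteq\mathbb F_p^2$ be the graph of polynomial $j$. Then $|\Gamma_j|=p$, and $|\Gamma_i\cap\Gamma_j|\le2$ for $i\ne j$. Graphs in the same class are disjoint.

For $z:\mathbb F_p^2\to\mathbb Z_{2p}$, define the clocks $\theta_j(z)=\sum_{g\in\Gamma_j}z(g)\in\mathbb Z_{2p}$. The uncompressed table is
$$|\Psi\rangle=(2p)^{-p^2/2}\sum_z|z\rangle\bigotimes_{j=0}^{n-1}|\phi_j(\theta_j(z))\rangle.$$

Define a unitary $W_i$ in two steps.

1. Controlled on $z$, advance each process $j\ne i$ by $|\Gamma_i\cap\Gamma_j|$ steps, starting from step $\theta_j(z)$. Leave process $i$ alone.
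2. Replace $z$ by $z'=z+\mathbf 1_{\Gamma_i}$.

This takes two rounds of parallel queries. A query can be skipped coherently by giving it an answer register in state $|+\rangle^{\otimes w}$.

For every $j$ we have $\theta_j(z')=\theta_j(z)+|\Gamma_i\cap\Gamma_j|$. So each process $j\ne i$ ends in the state prescribed by its new clock. Clock $i$ has advanced by $p$ while its process has not moved. By (9),
$$W_i|\Psi\rangle=(-1)^{Y_i}|\Psi\rangle.\tag{10}$$
A Hadamard test on $W_i$ therefore reads $Y_i$ and leaves the table unchanged.

### 5.3 Compression

Call $j$ *active* at $z$ if $\theta_j(z)\bmod p<\Lambda$. An inactive process is in state $\pm|0\rangle$. It needs no workspace, since its sign can be absorbed into the amplitude of $z$.

For uniform $z$, the clocks in one class are independent and uniform. The expected number of active processes in a class is at most $\Lambda$. By the Chernoff bound, that number exceeds $2\Lambda$ with probability at most $e^{-\Lambda/3}$. Call $z$ *light* if it has at most
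$$K=2\Lambda\lceil n/p\rceil=n^{4/5+o(1)}$$
active processes. The fraction of $z$ that are not light is $\beta\le ne^{-\Lambda/3}$.

The compressed table $|\tilde\Psi\rangle$ has the register $z$ and $2K$ workspaces. For light $z$, it holds the active processes in increasing order of $j$, followed by blank workspaces, with the inactive signs absorbed. For other $z$, all workspaces are blank. The table uses
$$p^2\lceil\log(2p)\rceil+2Kwn^{o(1)}=n^{4/5+o(1)}w$$
qubits.

Define $\tilde W_i$ as follows. When both $z$ and $z'$ are light, do the following, controlled on $z$:

1. Assign a blank workspace to each process that is active at $z'$ but not at $z$.
2. Advance the assigned processes as in $W_i$.
3. Permute the workspaces into the order required for $z'$.

For other $z$, skip these steps. Finally replace $z$ by $z'$. This is a unitary using two rounds.

A process that is inactive at both $z$ and $z'$ undergoes only identity steps, because it advances by at most two and $\Lambda\ge2$. So the calculation behind (10) remains exact whenever $z$ and $z'$ are light. Hence
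$$\big\|\tilde W_i|\tilde\Psi\rangle-(-1)^{Y_i}|\tilde\Psi\rangle\big\|\le2\sqrt{2\beta}.\tag{11}$$

### 5.4 Evaluating scrypt

**Preparation.** Put each table's register $z$ in uniform superposition. Compute $X_0,\dots,X_n$ classically, keeping only the checkpoints and the current label. When $X_j$ is available, for $j<n$, apply the sign $(-1)^{Y_j}$ to the light $z$ with $\Lambda\le\theta_j(z)<p+\Lambda$.

Then, for light $z$, run each active process for $\theta_j(z)\bmod p$ steps. The processes run in parallel and take fewer than $\Lambda$ rounds. By (9) and the definition of the idle steps, the result is exactly $|\tilde\Psi\rangle$.

**Second phase.** For $i=n+1,\dots,2n$, read $X_{c_i}$ by Hadamard tests on all $w$ tables in parallel. Then compute $X_i$ with one classical query.

The algorithm uses at most $4n+\Lambda$ rounds and $n^{4/5+o(1)}w^2$ qubits. By (11), one test on an ideal table is within trace distance $O(\sqrt\beta)$ of returning the correct bit and the same table. A hybrid argument over the $nw$ tests bounds the total error by $O(nw\sqrt\beta)=2^{-\Omega(n^{1/5})}$. ∎

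## 6. Scope and open questions

Theorem 3(b) is consistent with Theorem 4 because the extracted pebbling may depend on the whole graph, including future indices $c_i$. The classical quadratic bound relies on the evaluator not knowing those indices.

The scrypt algorithm is asymptotic. As in the model of [ACPRT17], computation between queries is free, so it is not a practical attack. The exact exponent, between $3/2$ and $9/5$, remains open.

Theorem 1 needs $w=\Omega(\log^2(nT))$, whereas logarithmic label length suffices classically. It bounds the cost of evaluation, including the unitary evaluation circuit used inside Grover search. It does not address password searches that never evaluate the function as a subroutine.

## References

* [ABH17] J. Alwen, J. Blocki, B. Harsha. Practical graphs for optimal side-channel resistant memory-hard functions. CCS 2017.
* [ABP17] J. Alwen, J. Blocki, K. Pietrzak. Depth-robust graphs and their cumulative memory complexity. EUROCRYPT 2017.
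* [ABP18] J. Alwen, J. Blocki, K. Pietrzak. Sustained space complexity. EUROCRYPT 2018.
* [ACPRT17] J. Alwen, B. Chen, K. Pietrzak, L. Reyzin, S. Tessaro. Scrypt is maximally memory-hard. EUROCRYPT 2017.
* [AS15] J. Alwen, V. Serbinenko. High parallel complexity graphs and memory-hard functions. STOC 2015.
* [BC82] A. Borodin, S. Cook. A time-space tradeoff for sorting on a general sequential model of computation. SIAM J. Comput., 1982.
* [Ben89] C. Bennett. Time/space trade-offs for reversible computation. SIAM J. Comput., 1989.
* [BHL22] J. Blocki, B. Holman, S. Lee. The parallel reversible pebbling game: analyzing the post-quantum security of iMHFs. TCC 2022; arXiv:2110.04191.
* [BK23] P. Beame, N. Kornerup. Cumulative memory lower bounds for randomized and quantum computation. arXiv:2301.05680.
* [BLZ21] J. Blocki, S. Lee, S. Zhou. On the security of proofs of sequential work in a post-quantum world. ITC 2021.
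* [BZ17] J. Blocki, S. Zhou. On the depth-robustness and cumulative pebbling cost of Argon2i. TCC 2017.
* [CFHL21] K.-M. Chung, S. Fehr, Y.-H. Huang, T.-N. Liao. On the compressed-oracle technique, and post-quantum security of proofs of sequential work. EUROCRYPT 2021.
* [DNW05] C. Dwork, M. Naor, H. Wee. Pebbling and proofs of work. CRYPTO 2005.
* [DZ26] M. Ding, M. Zhandry. Compressed oracle duality. arXiv:2611.00609.
* [Fey86] R. Feynman. Quantum mechanical computers. Found. Phys., 1986.
* [GHLPY26] S. Garg, S. He, Y. Li, P. Papakonstantinou, X. Yang. Systematic data structure lower bounds via the query-with-sketch model. arXiv, September 2026.
* [GJX26] M. Gao, Z. Ji, Z. Xie. Quantum query advantage requires space. arXiv:2609.29497.
* [HHL26] Z. Hao, Z. Huang, Q. Liu. On the need for (quantum) memory with short outputs. arXiv:2602.23763.
* [KŠW07] H. Klauck, R. Špalek, R. de Wolf. Quantum and classical strong direct product theorems and optimal time-space tradeoffs. SIAM J. Comput., 2007.
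* [NW94] N. Nisan, A. Wigderson. Hardness vs randomness. J. Comput. Syst. Sci., 1994.
* [Per09] C. Percival. Stronger key derivation via sequential memory-hard functions. BSDCan 2009.
* [Sav70] W. Savitch. Relationships between nondeterministic and deterministic tape complexities. J. Comput. Syst. Sci., 1970.
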